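\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{mathrsfs,amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Dyson's Brownian motion as the local limit of the liberation process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the microscopic dynamics of the eigenvalues of Hermitian matrices which are being liberated by unitary Brownian motions from an arbitrary initial position. We treat sums, products and, for atomless marginals, all non-composite polynomials in at least two variables. In a space-time window of size $1/N$ around any positive time and most bulk energies, the eigenvalues converge to the stationary infinite Dyson Brownian motion, with explicit diffusivity and drift. They forget the past in time $1/N$, which is optimal. The same holds for polynomials in Hermitian Brownian motions. The proof rests on a Liouville theorem for the infinite Dyson Brownian motion, and takes no local law as input.
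\end{abstract}
\maketitle

\section{Introduction}
Take two projections $P,Q$ in a tracial $W^*$-probability space and a free unitary Brownian motion $(U_t)$ which is free from them. The operator $PU_tQU_t^*P$, Demni's free Jacobi process \cite{Dem}, is the simplest observable of Voiculescu's liberation process \cite{Voi6}. After the works of Collins and Kemp \cite{CK} and of Izumi and Ueda \cite{IU}, Hamdi \cite{Ham} described its spectral distribution for every initial pair: apart from atoms at $0$ and $1$, it has a density at each positive time. This density is the macroscopic profile of $N$ moving eigenvalues, those of the matrix liberation process \cite{Ueda}. We ask how the individual eigenvalues move, for general observables and general initial data.

The expected answer comes from Dyson \cite{Dys}. The eigenvalues of a Hermitian Brownian motion form a Markov process, and he predicted that it reaches local equilibrium in time of order $1/N$. The equilibrium dynamics is the infinite Dyson Brownian motion, or extended sine process \cite{Spo,NF,KT}. Relaxation is now well understood for this model \cite{LSY}, and Kawamoto and Osada \cite{KO} proved dynamical universality for certain log-gases. These works use a closed system of equations for the eigenvalues. There is such a system for two projections, but already for a sum of two matrices the coefficients depend on the eigenvectors.

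For models without a closed system, the universality theorems known to us concern a single time. Figalli and Guionnet \cite{FG} treated perturbative several-matrix models. Che and Landon \cite{CL} treated sums of Haar-rotated matrices under regularity assumptions, using an auxiliary diffusion designed to imitate Dyson's. Recently Guionnet, Huang and Wang \cite{GHW} obtained bulk universality for non-composite polynomials in Wigner matrices, through the loop equations of Bourgade and Huang \cite{BH}. Here we identify the whole space-time limit.

Let $W_j^N$ be independent Hermitian Brownian motions of size $N$, with filtration $(\mathscr F_t)$, normalized by $\EE(\Tr YW^N_j(t))^2=t\Tr Y^2/N$ for Hermitian $Y$. Let $U_j^N$ solve $dU_j^N=i\,dW_j^NU_j^N-\frac12U_j^Ndt$ with $U_j^N(0)=I$. Let $X_1^N(0),\dots,X_n^N(0)$ be deterministic Hermitian matrices, uniformly bounded in norm, which converge in joint distribution. We assume nothing else on their relative position. We consider two dynamics:
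\begin{align*}
\text{liberation:}&\quad X^N_1(t)=X^N_1(0),\qquad X^N_j(t)=U^N_j(t)X^N_j(0)U^N_j(t)^*\quad(2\le j\le n),\\
\text{addition:}&\quad X^N_j(t)=X^N_j(0)+W^N_j(t)\quad(1\le j\le n).
\end{align*}
Fix $t>0$ and denote by $X_1,\dots,X_n$ the limit in distribution of $X^N(t)$. Let $h$ be a self-adjoint noncommutative polynomial, let $\lambda_\alpha(\cdot)$ be the eigenvalues of $H^N(\cdot)=h(X^N(\cdot))$, and let $\mu$ be the law of $H=h(X)$. A polynomial is \emph{composite} if it equals $f(g)$ with $g$ a noncommutative polynomial and $f$ a one-variable polynomial of degree at least two. We assume that one of the following holds.
\begin{enumerate}
\item[(a)] Liberation, $h=X_1+X_2$, and neither $X_1$ nor $X_2$ is a scalar.
\item[(b)] Liberation, $h=X_1X_2X_1$, and neither $X_1^2$ nor $X_2$ is a scalar.
\item[(c)] Liberation, $h$ is non-composite and involves at least two variables, and the laws of the $X_j$ have no atoms.
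\item[(d)] Addition, and $h$ is non-constant and non-composite.
\end{enumerate}
Write $(\mathcal S_s)_{s\in\R}$ for the extended sine process of density one.

\begin{teo}\label{main}
The non-atomic part of $\mu$ has a density $\rho$. Let $A>0$ and $V$ be the functions given by \eqref{AV} below, and set
\[
\Xi^{N,E}_s=\sum_{\alpha=1}^N\delta_{\rho(E)\,[\,N(\lambda_\alpha(t+s/N)-E)-V(E)s\,]},\qquad \gamma(E)=A(E)\rho(E)^2 .
\]
Let $s_1,\dots,s_k\in\R$, let $F$ be a bounded vaguely continuous function of $k$ point configurations, and let $T_N\to\infty$ with $T_N\le Nt$. Then
\[
\int\EE\,\Big|\EE\big[F(\Xi^{N,E}_{s_1},\dots,\Xi^{N,E}_{s_k})\,\big|\,\mathscr F_{t-T_N/N}\big]-\EE F(\mathcal S_{\gamma(E)s_1},\dots,\mathcal S_{\gamma(E)s_k})\Big|\,\rho(E)\,dE\longrightarrow0 .
\]
\end{teo}

The choice $T_N=Nt$ gives unconditional convergence. In general the theorem says that full knowledge of the matrices at time $t-T_N/N$ is asymptotically useless for predicting the local spectrum at time $t$. This fails for bounded $T_N$, since $\mathcal S$ is correlated in time. So the relaxation time is exactly of order $1/N$. The statement concerns finite-dimensional distributions and most energies. We obtain neither a rate nor convergence at a prescribed energy.

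The limit is identified by our second result, whose terms are made precise in Sections \ref{prelim} and \ref{dyson}. It assumes no stationarity, no Markov property and no absence of collisions.

\begin{teo}\label{liouville}
Let $(S_s)_{s\in\R}$ be a stochastically continuous process of meromorphic Herglotz functions whose poles $x_\alpha$ have negative integer residues and are listed with multiplicity. Suppose that it solves the martingale problem
\[
dS(w)=S(w)S'(w)\,ds+dM(w),\qquad d\langle M(w),M(w')\rangle=\sum_\alpha\frac{ds}{(x_\alpha-w)^2(x_\alpha-w')^2},
\]
and that
\[
\sup_{s\in\R,\ \im w>0}\EE\exp\big((\im w)^2|S_s(w)-i|^2/8\big)<\infty .
\]
Then its poles, divided by $\pi$, have the finite-dimensional distributions of $(\mathcal S_{s/\pi^2})_{s\in\R}$.
\end{teo}

This is a bulk counterpart, for $\beta=2$, of the characterization of Airy line ensembles by Huang and Zhang \cite{HZ}. For the infinite dynamics started from a given configuration, see \cite{KT2,Tsai}.

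Several ideas come from earlier work. Random Herglotz functions serve as local limits in \cite{AW}. Equidistribution of eigenvectors is used to close local equations in \cite{GHW}, where the non-composite condition also appears. We deduce equidistribution from a property of the limit operator, in the spirit of \cite{ALM}. Lemma \ref{cycles} adapts the dual systems of \cite{Voi5} and the trace-class commutator argument of \cite{CoS,CS}. Determinants of ratios of characteristic polynomials appear in \cite{BOS}, our contour shift is modelled on \cite{Joh}, and moments are bounded by loop equations as in \cite{BMP}.

Section \ref{prelim} collects the results that we quote, and Section \ref{setting} sets up the notation. Section \ref{operator} studies the operator $H$. Theorem \ref{liouville} is proved in Section \ref{dyson} and Theorem \ref{main} in Section \ref{matrices}. Section \ref{special} computes the diffusivity in some examples.

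\section{Preliminaries}\label{prelim}

\subsection{Cauchy transforms and Herglotz functions}
For a finite complex measure $\nu$ on $\R$, put $C\nu(z)=\int(x-z)^{-1}d\nu(x)$. We use three classical facts \cite{CMR}.

The boundary values $C\nu(E\pm i0)$ exist almost everywhere, and their difference is $2\pi i$ times the density of the absolutely continuous part of $\nu$. Next, uniformly in $w\notin\R$ and also for the boundary values,
\begin{equation}\label{weak}
\operatorname{Leb}\{E:|C\nu(E+w)|>\lambda\}\le C\|\nu\|/\lambda .
\end{equation}
Finally, let $\nu\ge0$ and $f\in L^1(\nu)$. For almost every $E$ with respect to the singular part of $\nu$, we have $|C\nu|\to\infty$ and $C(f\nu)/C\nu\to f(E)$ at $E+i\eta$ as $\eta\downarrow0$ (Poltoratski \cite{Pol}).

Let $\mathscr X$ be the space of functions on $\C\setminus\R$ of the form
\[
S(w)=c+bw+\sum_\alpha\Big(\frac1{x_\alpha-w}-\frac{x_\alpha}{1+x_\alpha^2}\Big),\qquad c,x_\alpha\in\R,\quad b\ge0,\quad\sum_\alpha\frac1{1+x_\alpha^2}<\infty,
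\]
with the topology of locally uniform convergence. The configuration $\sum\delta_{x_\alpha}$ depends continuously on $S$. For non-real $w_0$ we have $|S(w)|\le C(w,w_0)|S(w_0)|$ locally uniformly in $w$, and the sets $\{|S(w_0)|\le K\}$ are compact. Moreover $|S'(w)|$ and $\sum|x_\alpha-w|^{-2}$ are at most $\im S(w)/\im w$. We write
\[
\Gamma(w,w')=\sum_\alpha\frac1{(x_\alpha-w)^2(x_\alpha-w')^2}=\partial_w\partial_{w'}\frac{S(w)-S(w')}{w-w'} .
\]

\subsection{Two results on free variables}
\begin{teo}[\cite{Bia2}]\label{biane}
At every positive time, the law of the free unitary Brownian motion has a continuous density on the unit circle.
\end{teo}
\begin{teo}[{\cite[Theorem A]{Vol}}]\label{bertini}
If $h\in\C\langle X_1,\dots,X_n\rangle$ is non-constant and non-composite, then for all but finitely many $E\in\C$ the polynomial $h-E$ is not a product of two non-constant polynomials.
\end{teo}

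\subsection{The extended sine process}
The process $\mathcal S$ is determinantal in space and time. Its kernel at $(s,x;s',x')$ is the integral of $e^{\pi^2u^2(s'-s)/2}\cos\pi u(x-x')\,du$ over $[0,1]$ if $s\le s'$, and minus the integral over $[1,\infty)$ if $s>s'$. We only need the following fact.
\begin{teo}[\cite{NF,KT}]\label{gue}
The eigenvalues of $\pi^{-1}NW_1^N(1+s/N)$ converge, in finite-dimensional distributions, to $(\mathcal S_{s/\pi^2})_{s\in\R}$.
\end{teo}

\section{Setting and notation}\label{setting}
The index $j$ runs over the moving matrices. Put $t_0=t/2$ and $(a\otimes b)\#Y=aYb$. Let $\mathscr P_0=\C\langle X_1,\dots,X_n\rangle$, with its free difference quotients $\partial_l$. Let $\mathscr P$ be obtained by adjoining self-adjoint variables $Z_{j,k}$, $k\ge0$, to be evaluated at the Gaussian matrices $\int_0^{t_0}(r/t_0)^kdW^N_j(r)$. Set $\xi_j=Z_{j,0}/t_0$.

The derivation $\delta_j:\mathscr P\to\mathscr P\otimes\mathscr P$ kills the generators whose (first) index is not $j$. For addition, $\delta_jX_j=1\otimes1$ and $\delta_jZ_{j,k}=1\otimes1/(k+1)$. For liberation,
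\[
\delta_jX_j=i(1\otimes X_j-X_j\otimes1),\qquad \delta_jZ_{j,k}=\frac{1\otimes1}{k+1}+i(1\otimes Z_{j,k+1}-Z_{j,k+1}\otimes1).
\]
We write
\[
\delta_jh=\sum_ka_{jk}\otimes b_{jk}=\sum_kb_{jk}^*\otimes a_{jk}^*,
\]
where the second equality expresses that $h=h^*$. For $G(z)=(h-z)^{-1}$ we put $\delta_jG=-\sum_kGa_{jk}\otimes b_{jk}G$.

For Hermitian $Y$, let $\nabla_{j,Y}$ be the vector field on tuples of matrices such that $\nabla_{j,Y}y=\delta_jy\#Y$ for $y\in\mathscr P$. Extend it linearly to all matrices $Y$. In terms of the matrix units $e_{pq}$, the generator of $X^N$ is
\[
\mathcal G=\frac1{2N}\sum_j\sum_{p,q}\nabla_{j,e_{pq}}\nabla_{j,e_{qp}} .
\]
Let $\tr=\Tr/N$.

\begin{lem}\label{ibp}
Evaluate $X$ at $X^N(t')$, where $t'\ge t_0$. Let $\Theta$ be a polynomial in the generators and in resolvents of $H^N(t')$. Let $F$ be a $C^1$ function of finitely many generators, with polynomially bounded gradient. Then
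\begin{equation}\label{IBP}
\EE\big[F\,\big((\tr\otimes\tr)\delta_j\Theta-\tr(\xi_j\Theta)\big)\big]+N^{-2}\,\EE\,\nabla_{j,\Theta}F=0 .
\end{equation}
\end{lem}
\begin{proof}
Fix a Hermitian $Y$. Put $O_r=\exp(i\varepsilon\min(r/t_0,1)Y)$ for liberation and $O_r=I$ for addition. Replace $dW_j^N$ by
\[
O_r\,dW_j^N\,O_r^*+\varepsilon t_0^{-1}1_{r\le t_0}Y\,dr .
\]
This replaces $U^N_j(t')$ by $e^{i\varepsilon Y}U^N_j(t')$ for liberation, and $W_j^N(t')$ by $W_j^N(t')+\varepsilon Y$ for addition. In both cases the derivative of the generators at $\varepsilon=0$ is given by $\nabla_{j,Y}$. The first term above is again a Hermitian Brownian motion, so the Cameron--Martin formula gives
\[
\EE\nabla_{j,Y}F=N\,\EE[F\Tr(\xi_jY)].
\]
Apply this to $Y=e_{pq}$ and $F\Theta_{pq}$, and sum over $p,q$.
\end{proof}

The norms of the generators have moments of all orders, uniformly in $N$ and in bounded times. If $t_N\to t$, the family $(X^N(t_N),Z^N)$ converges in distribution, in probability, to the same family built from free Brownian motions which are free from the initial data. This is the standard consequence \cite{Bia1} of asymptotic freeness \cite{Voi91}: the Euler approximations of $U_j^N$ and the Riemann sums for $Z^N_{j,k}$ converge in $L^2(\EE\tr)$ uniformly in $N$.

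Let $(M,\tau)$ be the von Neumann algebra generated by this limit family. Taking $F=1$ in \eqref{IBP} gives
\begin{equation}\label{SD}
(\tau\otimes\tau)\delta_j\Theta=\tau(\xi_j\Theta)
\end{equation}
for $\Theta\in\mathscr P$. By power series and analytic continuation, $\Theta$ may also contain resolvents of $H$.

Let $\mathcal N=\{H\}'\cap M$, with trace-preserving conditional expectation $\mathcal E$. For $y\in M$ define $\phi_E(y)$ and $m_y$ by
\[
\tau(yf(H))=\int f(E)\phi_E(y)\,d\mu(E),\qquad m_y(z)=\tau(yG(z)).
\]
Note that $\phi_E(qy)=\phi_E(yq)$ for $q\in\mathcal N$. The diffusivity and the velocity in Theorem \ref{main} are
\begin{equation}\label{AV}
A(E)=\sum_{j,k,l}\phi_E(a_{jk}b_{jl})\,\phi_E(a_{jl}b_{jk}),\qquad V(E)=\tfrac12\phi_E(c),\quad\text{where }c=\sum_j\delta_jh\#\xi_j=c^* .
\end{equation}

\section{Analysis of the operator $H$}\label{operator}
In this section ``almost every $E$'' refers to the non-atomic part of $\mu$. We work in the algebra of operators affiliated with $M$, in which one-sided inverses are two-sided.

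Put $(y\otimes y')\star X=yX\otimes y'-y\otimes Xy'$. For $g\in\mathscr P_0$ we have $\sum_l\partial_lg\star X_l=g\otimes1-1\otimes g$. For liberation, moreover, $\delta_jg=-i\,\partial_jg\star X_j$.

\begin{lem}\label{cycles}
Let $T_1,\dots,T_n$ belong to the projective tensor square of $M$ and satisfy $\sum_lT_l\star X_l=0$. Then $T_l\star X_l=0$ in $L^2(M)\otimes L^2(M)$ for each $l$. In cases {\rm(c)} and {\rm(d)}, all the $T_l$ vanish there, and $X_1,\dots,X_n$ satisfy no polynomial relation.
\end{lem}
\begin{proof}
Let $M_0$ be generated by the limiting initial data and the free unitary Brownian motions $U_j$ at time $t$; for addition, use the semicircular variables $W_j$ instead. Let $\Pi$ be the projection of $L^2(M_0)$ onto $\C1$.

Fix $j$ and write $M_0=M'*B$, where $B$ is generated by $U_j$ or $W_j$. Then $L^2(M_0)=\mathcal K\otimes L^2(B)$, where $\mathcal K$ is spanned by $1$ and the reduced words ending in $M'$. The algebra $M'$ acts on the first factor only, and so does $B$ on $(\mathcal K\ominus\C1)\otimes L^2(B)$. Hence an operator $D=1\otimes D_0$ commutes with $M'$, and $[D,y]=[D_0,y]\oplus0$ for $y\in B$.

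For addition, let $D_0$ be the annihilation operator divided by $\sqrt t$, so that $[D,X_j]=\Pi$. For liberation, let $\varrho$ be the density of $U_j$, and let $D_0f$ be the Riesz projection of $\varrho f$. This operator is bounded by Theorem \ref{biane}. It satisfies $[D,U_j]=\Pi U_j$, whence $[D,X_j]=[\Pi,X_j]$. In both cases $D$ commutes with $X_l$ for $l\ne j$.

Suppose first that the $T_l$ have their legs in $W^*(X)$. Identify $y\otimes y'$ with the rank-one operator $y'\Pi y$. Then $T_l$ is of trace class and $T_l\star X_l=[T_l,X_l]$, so
\[
0=\Tr\Big(D\sum_l[T_l,X_l]\Big)=-\Tr(T_j[D,X_j]).
\]
Thus $\tau\otimes\tau$ kills $T_j$ for addition, and $T_j\star X_j$ for liberation.

In general, let $\mathcal E_0$ be the expectation onto $W^*(X)$ and let $u,v\in M$. The map $y\otimes y'\mapsto\mathcal E_0(uy)\otimes\mathcal E_0(y'v)$ commutes with each $\star X_l$. Applying it first, we get $T_j=0$, respectively $T_j\star X_j=0$. For liberation, the case $l=1$ then follows from the hypothesis. If the law of $X_l$ has no atom, $\star X_l$ is injective on $L^2(M)\otimes L^2(M)$, which settles case (c).

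Finally, in cases (c) and (d), a relation $g(X)=0$ gives $\partial_lg(X)=0$ for all $l$. If $g$ is non-constant, some $(\tau\otimes\id)\partial_lg$ is a nonzero relation of smaller degree. This descent is impossible.
\end{proof}

Let $q\in\mathcal N$ be a projection. For almost every $E$, the form $\phi^q_E=\phi_E(\,\cdot\,q)$ is positive on $\mathscr P_0$. Its left kernel
\[
I^q_E=\{g\in\mathscr P_0:\phi_E^q(g^*g)=0\}
\]
is a left ideal containing $h-E$. It does not contain $1$ when $\phi_E(q)>0$.

\begin{lem}\label{transfer}
Let $\delta$ be one of the $\delta_j$ or, in cases {\rm(c)} and {\rm(d)}, one of the $\partial_l$. For almost every $E$, every $g\in I^q_E$ and every linear form $\psi$ on $\mathscr P_0$ vanishing on $I^q_E$,
\begin{equation}\label{tr}
(\id\otimes\psi)\delta g=g\,(H-E)^{-1}(\id\otimes\psi)\delta h .
\end{equation}
\end{lem}
\begin{proof}
The elements of $I_E^q$ of degree at most $d$ form the kernel of a measurable Gram matrix. So they are spanned by finitely many sections $g_E=\sum_{|w|\le d}c_w(E)w$, where the $w$ are words and the $c_w$ are bounded Borel functions. For such a section $\sum_ww\,c_w(H)q=0$, since the squared $L^2$ norm of this operator is $\int\phi^q_E(g_E^*g_E)d\mu$.

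Take rational $E_0$ and $\varepsilon>0$, and put $J=[E_0-\varepsilon,E_0+\varepsilon]$ and $J'=(E_0-2\varepsilon,E_0+2\varepsilon)$. Let $p$ be the largest projection such that $pw1_{J'}(H)=0$ for all $|w|\le d$. Then $\tau(1-p)\le C_d\,\mu(J')$. Set
\[
\gamma_w=c_w(H)1_J(H)q,\qquad R_k=1_{\R\setminus J'}(H)(H-E_0)^{-k-1},
\]
and define
\[
T_l=\sum_wp\,(\partial_lw)\,\gamma_w-\sum_w\sum_{k\ge0}pwR_k\,(\partial_lh)\,(H-E_0)^k\gamma_w .
\]
Here left factors act on the first leg and right factors on the second. The series converges geometrically in the projective norm.

Apply $\star X_l$ and sum over $l$. The first term gives $\sum_wpw\otimes\gamma_w$, because $\sum_ww\gamma_w=0$. The second term telescopes to the same value. By Lemma \ref{cycles}, the expression for $T_l$ therefore vanishes when $\partial_l$ is replaced by $\delta$.

Now apply $\tau(v\,\cdot\,f(H))$ to the second leg, with $v\in\mathscr P_0$ and $f$ bounded Borel. For almost every $E\in J$ we obtain \eqref{tr} multiplied on the left by $p$, with $g=g_E$ and $\psi=\phi^q_E(v\,\cdot\,)$. On any finite-dimensional subspace, these forms $\psi$ exhaust the forms vanishing on $I_E^q$. Let $J$ shrink to $E$. Since $E$ is not an atom, $\tau(p)\to1$, and \eqref{tr} follows.
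\end{proof}

\begin{pro}\label{ND}
Let $q,q'\in\mathcal N$ be projections. For almost every $E$ with $\phi_E(q)\phi_E(q')>0$, some $\delta_jh$ has a nonzero image in $\mathscr P_0/(I_E^{q'})^*\otimes\mathscr P_0/I_E^q$.
\end{pro}
\begin{proof}
Write $I=I^q_E$. What we prove for $I$ also applies to $I^{q'}_E$.

\emph{Case (a).} Since $\delta_2h=i(1\otimes X_2-X_2\otimes1)$, it suffices to show that $1$ and $X_2$ are independent modulo $I$. Suppose that $g=X_2-\beta\in I$. With $\psi(1)=1$, equation \eqref{tr} reads $g=g(H-E)^{-1}g$. Hence
\[
(X_2-\beta)(H-E)^{-1}(X_1-E+\beta)=0 .
\]
Neither outer factor is zero, so neither is invertible. Thus $E$ is the sum of an eigenvalue of $X_1$ and an eigenvalue of $X_2$. There are only countably many such $E$.

\emph{Case (b).} Since $\delta_2h=i(X_1\otimes X_2X_1-X_1X_2\otimes X_1)$, it suffices to show that $X_1$ and $X_2X_1$ are independent modulo $I$. Let $E\neq0$. Then $X_1\notin I$, for otherwise $h\in I$ and $1\in I$. Suppose that $g=(X_2-\beta)X_1\in I$. With $\psi(X_1)=1$, equation \eqref{tr} reads
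\[
X_2-\beta=g(H-E)^{-1}X_1(X_2-\beta).
\]
In particular $g\ne0$. Multiplying on the right by $X_1$ gives
\[
g(H-E)^{-1}(\beta X_1^2-E)=0 .
\]
So $\beta\neq0$, and $E/\beta$ is an eigenvalue of $X_1^2$. If $X_2-\beta$ were invertible, the first identity would make $g$ invertible, and the second would make $X_1^2$ a scalar. So $\beta$ is an eigenvalue of $X_2$, and again $E$ lies in a countable set.

\emph{Cases (c) and (d).} Let $d=\deg h$. We claim that the only elements of $I$ of degree at most $d$ are the multiples of $h-E$. Otherwise choose another one, $g$, of minimal degree $k\ge1$. The words of length less than $k$ are then independent modulo $I$. Let $X_lw$ be a word of length $k$ occurring in $g$. Choose $\psi$ vanishing on $I$ and on all words of length less than $k$ other than $w$, and normalize it so that $(\id\otimes\psi)\partial_lg=1$.

By \eqref{tr}, $1=g(H-E)^{-1}f$ for some $f\in\mathscr P_0$, and so $fg=H-E$. By Lemma \ref{cycles}, $fg=h-E$ in $\mathscr P_0$. Outside a finite set of $E$, Theorem \ref{bertini} forces $f$ to be constant. This contradicts the choice of $g$ and proves the claim.

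In case (d), some $\partial_jh$ is nonzero and both its legs have degree less than $d$, so we are done.

In case (c), $\delta_jh$ has total degree at most $d$. If its image vanishes, it is therefore a combination of $(h-E)\otimes1$ and $1\otimes(h-E)$. Suppose that this holds for all $j\ge2$. Consider a word $w=w'w''$ cut between two different letters, one of which is $X_j$ with $j\ge2$. The coefficient of $w'\otimes w''$ in $\delta_jh$ is $\pm i$ times that of $w$ in $h$, so the latter is zero. Thus $h=\sum_lf_l(X_l)$ and $\delta_jh=i(1\otimes f_j-f_j\otimes1)$. Some $f_j$ with $j\geq 2$ is non-constant, and it must then agree with a multiple of $h$ up to a constant. This is impossible because $h$ involves two variables.
\end{proof}

\begin{pro}\label{masa}
The non-atomic part of $\mu$ has a density $\rho$. Let $\Sigma$ be the set of non-atoms at which $\rho>0$, and let $e=1_\Sigma(H)$. Then $A>0$ almost everywhere on $\Sigma$, and $e\mathcal N=eW^*(H)$.
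\end{pro}
\begin{proof}
The image of $\delta_jh$ in Proposition \ref{ND} vanishes if and only if
\begin{equation}\label{van}
\sum_k\phi_E^{q'}(a_{jk}u)\,\phi^q_E(vb_{jk})=0\qquad\text{for all }u,v\in\mathscr P_0 .
\end{equation}
Moreover $A=\sum_{j,k,l}\phi_E(a_{jk}a_{jl}^*)\phi_E(b_{jl}^*b_{jk})$ is the sum of the squared norms of these images for $q=q'=1$. Hence $A>0$ almost everywhere. From now on we drop the index $j$.

Equation \eqref{SD} for $uG(z)v$ reads $\sum_km_{a_ku}m_{vb_k}=m_{c_0}$, where
\[
c_0=v\,(\tau\otimes\id)\delta u+\big((\id\otimes\tau)\delta v\big)u-v\xi u .
\]
Divide by $m_1^2$ and apply Poltoratski's theorem. This gives \eqref{van} with $q=q'=1$ almost everywhere for the singular part of $\mu$. By Proposition \ref{ND}, that part is atomic.

For $y,y'\in M$ and $z=E\pm i\eta$, put $T_z(y')=\frac\eta\pi\tau(y'G(z)yG(\bar z))$. We claim that, locally in Lebesgue measure,
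\begin{equation}\label{Tlim}
T_z(y')\longrightarrow\rho(E)\,\phi_E(y'\mathcal Ey)\qquad(\eta\downarrow0).
\end{equation}
By Cauchy--Schwarz, $\int|T_z(y')|dE\le\|y\|_2\|y'\|_2$. So it suffices to take $y$ in $\mathcal N+[H,M]$, which is dense in $L^2(M)$. For $y\in\mathcal N$, \eqref{Tlim} is Fatou's theorem. For $y=[H,x]$ both sides tend to, or equal, zero, because
\[
G(z)yG(\bar z)=xG(\bar z)-G(z)x+(z-\bar z)G(z)xG(\bar z).
\]

Now apply \eqref{SD} to $uG(z)yG(\bar z)v$ with $u,v,y\in\mathscr P$, and multiply by $\eta/\pi$:
\[
\sum_km_{a_ku}(z)T_z(vb_k)+\sum_kT_z(a_ku)m_{vb_k}(\bar z)=T_z(c_0)+\frac\eta\pi(\tau\otimes\tau)\big(uG(z)(\delta y)G(\bar z)v\big).
\]
The last term tends to zero almost everywhere. Let $z\to E+i0$ and $z\to E-i0$, and subtract the two limits. The jump of $m_x$ is $2\pi i\rho\,\phi_E(x)$. Hence, almost everywhere on $\Sigma$ and with $Q=\mathcal Ey$,
\[
\sum_k\phi_E(a_ku)\,\phi_E(vb_kQ)=\sum_k\phi_E(a_kuQ)\,\phi_E(vb_k).
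\]
By Kaplansky's density theorem this extends to all $u,v\in M$ and $Q\in\mathcal N$.

Let $q\le e$ be a projection of $\mathcal N$, and let $q'=e-q$. Take $Q=q$ and replace $u,v$ by $uq',qv$. The right side vanishes and we get \eqref{van}. By Proposition \ref{ND}, $\phi_E(q)\in\{0,1\}$ almost everywhere. So the expectation of $q$ onto $W^*(H)$ is a projection. It has the same trace, hence the same $L^2$ norm, as $q$, and therefore equals $q$.
\end{proof}

\section{Analysis of Dyson's martingale problem}\label{dyson}
Fix constants $m\in\C$, $A>0$ and $V\in\R$, with $\im m>0$. A \emph{test function} on $\mathscr X$ is $F(S)=\Psi(S(w_1),\dots,S(w_k))$ with $\im w_p>0$ and $\Psi\in C_c^\infty(\C^k)$. Put $w_{k+p}=\bar w_p$, and let $\Psi_p$ be the Wirtinger derivative with respect to $S(w_p)$. Define
\[
\mathcal LF=\sum_{p\le2k}\Psi_p\,\big(A(S(w_p)-\re m)-V\big)S'(w_p)+\frac A2\sum_{p,q\le2k}\Psi_{pq}\,\Gamma(w_p,w_q).
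\]
This is a bounded continuous function on $\mathscr X$. A \emph{solution} is a stochastically continuous $\mathscr X$-valued process $(S_s)_{s\in\R}$ with the following two properties. For every test function, $F(S_s)-\int^s\mathcal LF(S_r)dr$ is a martingale in the filtration of the process. Furthermore,
\begin{equation}\label{gauss}
\sup_{s\in\R,\ \im w>0}\EE\exp\big((\im w)^2|S_s(w)-m|^2/8\big)<\infty .
\end{equation}

Theorem \ref{liouville} concerns $(m,A,V)=(i,1,0)$. The general case reduces to it. Indeed, the martingale property extends as usual to test functions depending smoothly on time. With $\kappa=\im m$, it follows that
\begin{equation}\label{scale}
\hat S_{A\kappa^2s}(w)=\kappa^{-1}\big(S_s(w/\kappa+Vs)-\re m\big)
\end{equation}
is a solution for $(i,1,0)$. We work with these values through Proposition \ref{unique}.

For $S\in\mathscr X$, let $\zeta$ be an entire function with $\zeta'/\zeta=-S$. For $u\in\C$ and $v\notin\R$, set
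\[
R(u,v)=\frac{\zeta(u)}{\zeta(v)},\qquad K(u,v)=\frac{R(u,v)-1}{u-v}.
\]
Both are holomorphic. We write $R_s,K_s$ when $S=S_s$.

\begin{lem}\label{growth}
Let $u^\dagger=\re u+i\max(|\im u|,1)$. For a solution, $p\ge1$ and $\im v>0$, we have uniformly in $s$
\[
\|R_s(u,v)\|_{L^p}\le C\exp\Big(|\im u|-\im v+8p\,\frac{|u^\dagger-v|}{\sqrt{\im v}}\Big).
\]
\end{lem}
\begin{proof}
The function $|\zeta|$ is symmetric about $\R$ and increases with $|\im u|$. So $|R(u,v)|\le|R(u^\dagger,v)|$. Let $d$ be the hyperbolic length of the geodesic from $v$ to $u^\dagger$, and let $X$ be the modulus of $\int(S_s-i)dw$ along it. Then $|R_s(u^\dagger,v)|\le\exp(\im u^\dagger-\im v+X)$.

By \eqref{gauss} and Jensen's inequality, $\EE\exp(X^2/8d^2)\le C$. As $pX\le X^2/8d^2+2p^2d^2$, we get $\|e^X\|_{L^p}\le Ce^{2pd^2}$. Finally, with $r=|u^\dagger-v|/\sqrt{\im u^\dagger\im v}$, we have $d=2\operatorname{arsinh}(r/2)\le2\log(1+r)\le2\sqrt r$.
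\end{proof}

By symmetry and the maximum principle in $u$, the $L^p$ norms of $R_s$ and $K_s$ grow at most exponentially on each set $\{|\im v|\ge\varepsilon\}$. We may therefore define
\[
K^T(u,v)=\iint K(u+ia,v+b)\,p_T(a)p_T(b)\,da\,db,\qquad p_T(a)=\frac{e^{-a^2/2T}}{\sqrt{2\pi T}} .
\]

\begin{pro}\label{dual}
Let $r<s$, and let $\Lambda$ be a bounded function of a solution up to time $r$. Then
\[
\EE\big[\Lambda\det\big(K_s(u_i,v_j)\big)_{i,j\le k}\big]=\EE\big[\Lambda\det\big(K^{s-r}_r(u_i,v_j)\big)_{i,j\le k}\big].
\]
\end{pro}
\begin{proof}
Denote the $2k$ points by $w_p$, with charge $\epsilon_p=1$ for the $u_i$ and $\epsilon_p=-1$ for the $v_j$. Put
\[
F=\prod_p\zeta(w_p)^{\epsilon_p},\qquad C=\det\Big(\frac1{u_i-v_j}\Big)=\pm\prod_{p<q}(w_p-w_q)^{\epsilon_p\epsilon_q},\qquad\mathcal D=-\frac12\sum_p\epsilon_p\partial_{w_p}^2 .
\]
First let $u_i$ and $v_i$ lie in the same half-plane for each $i$, so that $F=\exp(-\sum_i\int_{v_i}^{u_i}S)$. Approximate the integrals by Riemann sums and truncate the exponential. By \eqref{gauss} and dominated convergence, the martingale property extends to $F$, with
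\[
\frac{\mathcal LF}F=-\frac12\sum_p\epsilon_pS(w_p)^2+\frac12\sum_pS'(w_p)+\frac12\sum_{p\ne q}\epsilon_p\epsilon_q\frac{S(w_p)-S(w_q)}{w_p-w_q}.
\]
The operator $\mathcal D$ kills each term in the expansion of the determinant $C$. Also $\partial_{w_p}\log F=-\epsilon_pS(w_p)$ and $\partial_{w_p}\log C=\sum_{q\ne p}\epsilon_p\epsilon_q/(w_p-w_q)$. Hence the right side equals $\mathcal D(CF)/CF$.

Thus $\EE[\Lambda CF(S_s)]$ solves $\partial_s=\mathcal D$ for $s\ge r$, in integrated form. By Lemma \ref{growth} and analytic continuation in the $u_i$, this holds for all $u_i$ away from the poles of $C$.

Since $K=R/(u-v)-1/(u-v)$, the determinant of $K$ is a linear combination of products of two factors. One is an expression $CF$ in some of the variables, and the other is a Cauchy determinant in the remaining ones. So $\EE[\Lambda\det K_s(u_i,v_j)]$ solves the same equation, and it has no poles.

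Let the $u_i$ move vertically and the $v_j$ horizontally. The equation becomes the heat equation on $\R^{2k}$, and our solution grows at most exponentially. It is therefore the Gaussian convolution of its value at time $r$. Expanding the determinant and using Fubini's theorem gives the result.
\end{proof}

\begin{pro}\label{unique}
Any two solutions have the same finite-dimensional distributions.
\end{pro}
\begin{proof}
The quantities $\EE[\Lambda\det K_s(u_i,v_j)]$, for all $k$, determine $\EE[\Lambda\prod_iR_s(u_i,v_i)]$: expand the determinant of $R/(u-v)=K+1/(u-v)$ and divide by $C$. Differentiating at $u_i=v_i$ gives $\EE[\Lambda\prod_iS_s(v_i)]$, with the $v_i$ in either half-plane. By \eqref{gauss}, these moments determine the measure $\EE[\Lambda;\,S_s\in\cdot\,]$.

Proposition \ref{dual} and induction on the number of times thus reduce the problem to one time. We must show that $\EE\det K_s(u_i,v_j)$ does not depend on the solution.

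Fix $u$ and $v$, with $\im v>0$; the other half-plane is symmetric. In the definition of $K^T$, shift the contour from $b$ to $b+iT$, which Lemma \ref{growth} permits. We have $p_T(b+iT)=p_T(b)e^{T/2-ib}$. Write $u'=u+ia$ and $v'=v+b+iT$. Then, at any time,
\[
K^T(u,v)=k_T(u,v)+\iint\frac{R(u',v')}{u'-v'}\,p_T(a)p_T(b)e^{T/2-ib}\,da\,db .
\]
Here $k_T$ is the same integral with $R$ replaced by $-1$. It is deterministic and does not depend on the solution.

Note that $e^{|a|-T/2}p_T(a)=p_T(|a|-T)$. Put $|a|=T+\sqrt T\alpha$ and $b=\sqrt T\beta$. By Lemma \ref{growth}, for large $T$ the $L^p$ norm of the double integral is at most
\[
C\sum_{\pm}\iint\frac{e^{8p(|\alpha|+|\beta|)-(\alpha^2+\beta^2)/2}}{|u'-v'|}\,d\alpha\,d\beta ,
\]
where the sum is over the sign of $a$. For $a<0$ we have $|u'-v'|\ge T-C$. For $a>0$ we have $|u'-v'|=\sqrt T\,|i\alpha-\beta+(u-v)/\sqrt T|$. Since $1/|z|$ is locally integrable in the plane, the bound is $O(T^{-1/2})$.

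Apply Proposition \ref{dual} with $\Lambda=1$ and $r=s-T$. The case $k=1$ shows that $k_T$ has a pointwise limit $k_\infty$. The general case then gives $\EE\det K_s(u_i,v_j)=\det k_\infty(u_i,v_j)$.
\end{proof}

We return to general $(m,A,V)$ and give a convergence criterion. For an integer $k\ge0$ and $\varepsilon>0$, define on the closed upper half-plane
\begin{equation}\label{Phi}
\Phi(S)=\frac{\overline{S-m}}{S-\bar m}\,\vartheta(|S-m|^2),\qquad\vartheta(r)=\frac{r^k}{(1+\varepsilon r)^{k+1}} .
\end{equation}
This function is smooth, and both it and its gradient are $O((1+|S|)^{-2})$.

\begin{pro}\label{crit}
Let $(S^N_s)_{s\ge-T_N}$, with $T_N\to\infty$, be continuous $\mathscr X$-valued processes adapted to filtrations $(\mathscr F^N_s)$. Let $\mathcal T\subset\R$ have full measure. Suppose that the following hold for all $r<s$ in $\mathcal T$.
\begin{enumerate}
\item[(C1)] For rational $w$ in the upper half-plane, rational $\varepsilon>0$ and all $k$, with $S=S_s^N(w)$,
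\[
\big|\EE[(S-m)(S-\bar m)\Phi(S)]\big|\le(\im w)^{-2}\,\EE\big[\im S\,(|\partial\Phi|+|\bar\partial\Phi|)(S)\big]+o(1).
\]
\item[(C2)] For every test function,
\[
\EE\Big[F(S^N_s)-F(S^N_r)-\int_r^s\mathcal LF(S^N_{s'})\,ds'\,\Big|\,\mathscr F^N_r\Big]\longrightarrow0\quad\text{in }L^1 .
\]
\end{enumerate}
Let $B_N\in\mathscr F^N_{-T_N}$ satisfy $\liminf\PP(B_N)>0$. Then a solution exists, and under $\PP(\,\cdot\,|B_N)$ the finite-dimensional distributions of $S^N$ at times in $\mathcal T$ converge to those of the solution.
\end{pro}
\begin{proof}
Both $|S-m|$ and $\im S$ are at most $|S-\bar m|$. Hence, at $r=|S-m|^2$,
\[
\im S\,(|\partial\Phi|+|\bar\partial\Phi|)\le2\vartheta+2r|\vartheta'|\le(2k+4)\vartheta .
\]
For $Y=(\im w)^2r/(1+\varepsilon r)$, condition (C1) therefore gives $\EE Y^{k+1}\le(2k+4)\EE Y^k+o(1)$. It follows that
\[
\limsup_N\EE Y^k\le2^k(k+1)!\le4^kk!\,.
\]
Since $\varepsilon$ is arbitrary, $S^N_s$ is tight. Every limit point of its conditional law satisfies the bound in \eqref{gauss} with the constant $2/\liminf\PP(B_N)$.

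Condition (C2) persists under conditioning on $B_N$. Applied to $F$ and $F^2$ for real $F$, it gives
\[
\limsup_N\EE\big[|F(S^N_s)-F(S^N_r)|^2\,\big|\,B_N\big]\le C_F|s-r| .
\]
By a diagonal argument, every subsequence has a further subsequence along which the finite-dimensional distributions converge at all times of $\mathcal T$. The limit extends to a stochastically continuous process on $\R$. Since $F$ and $\mathcal LF$ are bounded and continuous, (C2) and dominated convergence show that it is a solution. Proposition \ref{unique} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $x_\alpha$ be the eigenvalues of $NW^N_1(1+s/N)$, and put $S^N_s(w)=\sum_\alpha(x_\alpha-w)^{-1}$. By It\^o's formula, (C2) holds exactly with $(m,A,V)=(i,1,0)$. Gaussian integration by parts gives
\[
\EE\Big[\Big(S^2+\frac{1+wS/N}{1+s/N}\Big)\Phi\Big]=-\EE\sum_\alpha\frac1{x_\alpha-w}\Big(\frac{\partial\Phi}{(x_\alpha-w)^2}+\frac{\bar\partial\Phi}{(x_\alpha-\bar w)^2}\Big).
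\]
This implies (C1), because $\sum|x_\alpha-w|^{-3}\le\im S/(\im w)^2$. Proposition \ref{crit} and Theorem \ref{gue} produce one solution whose poles have the stated law. By Proposition \ref{unique}, the same is true of every solution.
\end{proof}

\section{Analysis of the eigenvalue dynamics}\label{matrices}
Fix $s\in\R$, and evaluate all polynomials at time $t+s/N$. Matrix entries are taken in an orthonormal eigenbasis of $H^N$. For $w\notin\R$ and $z=E+w/N$, put
\[
x_\alpha=N(\lambda_\alpha-E),\qquad g_y(w)=\tr(yG(z)),\qquad S(w)=g_1(w)=\sum_\alpha\frac1{x_\alpha-w}.
\]
In Lemmas \ref{QE} and \ref{coef}, $o(1)$ means convergence to zero in measure for $\rho(E)dE\otimes\PP$. By \eqref{weak}, each $g_y(w)$ is bounded in measure. We denote by $\mathcal R$ any polynomial in the norms of the generators whose coefficients do not depend on $N$ or on $s$ in a compact set. They may depend on $E$ and on the other fixed data.

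Let $m=m_1(E+i0)$, so that $\im m=\pi\rho(E)$. By the jump formula, there is a number $r_y(E)$ such that
\begin{equation}\label{ry}
m_y(E+i0)=\phi_E(y)m+r_y(E),\qquad m_y(E-i0)=\phi_E(y)\bar m+r_y(E).
\end{equation}

\begin{lem}\label{QE}
For every $y\in\mathscr P$,
\begin{gather}
\sum_{\alpha,\beta}\omega_{\alpha\beta}\,|y_{\alpha\beta}-\phi_E(y)\delta_{\alpha\beta}|^2=o(1),\qquad\omega_{\alpha\beta}=\frac1{1+x_\alpha^2}\Big(\frac1{1+|x_\beta|}+\delta_{\alpha\beta}\Big),\label{qe1}\\
\epsilon_y(w):=g_y(w)-\phi_E(y)S(w)-r_y(E)=o(1).\label{qe2}
\end{gather}
\end{lem}
\begin{proof}
Let $\varepsilon>0$, and choose $f\in C_c^1(\R)$ within $\varepsilon$ of $E\mapsto\phi_E(y)$ in $L^2(\mu)$. By Proposition \ref{masa}, $\|e(\mathcal Ey-f(H))\|_2\le\varepsilon$. Choose a smooth Lipschitz $\chi:\R\to[0,1]$, equal to $1$ on an open set $O$ with $\mu(\Sigma\setminus O)\le\varepsilon$. We let $\chi$ vanish at sufficiently many atoms of $\mu$ that
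\[
\tilde y=\chi(H)(y-f(H))\qquad\text{satisfies}\qquad\|\mathcal E\tilde y\|_2\le2\varepsilon .
\]
Define $\tilde y$ for the matrices by the same formula. For fixed $T$,
\[
\frac1N\sum_{\alpha,\beta}\frac{|\tilde y_{\alpha\beta}|^2}{1+T^2(\lambda_\alpha-\lambda_\beta)^2}=\Big\|\int_0^\infty e^{-r}e^{irTH^N}\tilde y\,e^{-irTH^N}dr\Big\|_2^2 .
\]
This converges in probability to the same expression in $M$. That expression tends to $\|\mathcal E\tilde y\|_2^2$ as $T\to\infty$, by the spectral theorem for $[H,\cdot\,]$. Hence, with probability tending to one,
\begin{equation}\label{near}
\frac1N\sum_{\alpha,\beta}\frac{|\tilde y_{\alpha\beta}|^2}{1+N|\lambda_\alpha-\lambda_\beta|}\le5\varepsilon^2 .
\end{equation}

For $E\in O\cap\Sigma$, decompose
\[
y-\phi_E(y)=\tilde y+\hat y+\big(f(E)-\phi_E(y)\big),\qquad\hat y=(1-\chi(H))(y-f(H))+f(H)-f(E).
\]
We estimate the three contributions to \eqref{qe1}. Since
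\[
\int\omega_{\alpha\beta}\,dE\le\frac C{N(1+N|\lambda_\alpha-\lambda_\beta|)},
\]
the contribution of $\tilde y$ has integral at most $C\varepsilon^2$ on the event \eqref{near}. Row $\alpha$ of $\hat y$ has norm at most $\mathcal R|\lambda_\alpha-E|$, so $\hat y$ contributes at most $\mathcal R/N$. The scalar contributes at most $2|f(E)-\phi_E(y)|^2\im S(i)$. As $\varepsilon$ is arbitrary, \eqref{qe1} follows.

Next, $1-\chi$ vanishes near $E$, $f$ is Lipschitz, and $E$ is not an atom. So $\tr(\hat yG(z))$ converges in probability to the boundary value of $\tau(\hat yG)$ at $E$. By \eqref{ry},
\[
\epsilon_y(w)=g_{\tilde y}(w)-m_{\tilde y}(E+i0)+\big(f(E)-\phi_E(y)\big)(S(w)-m)+o(1).
\]
On the event \eqref{near}, the first two terms are Cauchy transforms of measures of total variation at most $3\varepsilon$. Thus \eqref{weak} gives \eqref{qe2}.
\end{proof}

Put $\Theta_j=\sum_lb_{jl}G(z)a_{jl}$. Then $\sum_j\tr(\xi_j\Theta_j)=g_c$, and
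\[
\mathcal Q(w):=\sum_j(\tr\otimes\tr)\delta_j\Theta_j=-\sum_{j,k,l}g_{a_{jk}b_{jl}}\,g_{a_{jl}b_{jk}}+\sum_i\tr(c_i)\,g_{c_i'}
\]
for finitely many fixed $c_i,c_i'\in\mathscr P_0$. For $p=1,2$, put also
\[
\Gamma_p(w',w)=\sum_{j,k,l}\sum_{\alpha,\beta}\frac{(a_{jk}b_{jl})_{\alpha\beta}\,(a_{jl}b_{jk})_{\beta\alpha}}{(x_\alpha-w')^2(x_\beta-w)^p}.
\]

\begin{lem}\label{coef}
Up to errors $o(1)$,
\begin{gather*}
\mathcal Q-g_c=-A(S-m)(S-\bar m),\qquad-\tfrac12\mathcal Q'=\big(A(S-\re m)-V\big)S',\\
\Gamma_p(w',w)=A\sum_\alpha(x_\alpha-w')^{-2}(x_\alpha-w)^{-p}.
\end{gather*}
\end{lem}
\begin{proof}
We have $\sum_{\alpha,\beta}\omega_{\alpha\beta}|y_{\beta\alpha}|^2\le2\|y\|^2\im S(i)$. Cauchy--Schwarz and \eqref{qe1} then give the formula for $\Gamma_p$, as well as $g_y'=\phi_E(y)S'+o(1)$.

In $\mathcal Q$, replace each $g_y$ by $\phi_E(y)S+r_y$ and each $\tr(c_i)$ by $\tau(c_i)$. This yields a quadratic polynomial $\mathcal Q_E(S)$ with leading coefficient $-A$. By \eqref{qe2}, $\mathcal Q=\mathcal Q_E(S)+o(1)$ and $\mathcal Q'=\mathcal Q_E'(S)S'+o(1)$.

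Now apply \eqref{SD} to the $\Theta_j$ and take boundary values. By \eqref{ry}, the polynomial $\mathcal Q_E(S)-\phi_E(c)S-r_c$ vanishes at the two distinct points $m$ and $\bar m$. It therefore equals $-A(S-m)(S-\bar m)$. Since $\phi_E(c)=2V$, both remaining formulas follow.
\end{proof}

Lemma \ref{coef} gives convergence in measure only. To take expectations we shall insert cutoffs, and we need bounds on their derivatives. We have $\nabla_{j,Y}g_y=\tr(Y\Upsilon_{j,y})$, where, if $\delta_jy=\sum y'\otimes y''$,
\[
\Upsilon_{j,y}=\sum y''Gy'-\sum_kb_{jk}GyGa_{jk}.
\]
For $\im w>0$, we have $\|G\|\le N/\im w$ and $\Tr G^*G=N^2\im S/\im w$. Hence, in the unnormalized Hilbert--Schmidt norm,
\begin{equation}\label{HS}
\|\Theta_j\|_{HS}\le\mathcal RN\sqrt{\im S},\qquad\|\Upsilon_{j,y}\|_{HS}\le\mathcal RN^2\sqrt{\im S}.
\end{equation}
For $y\in\mathscr P_0$, the function $\mathcal Gg_y=\frac12\sum_j(\tr\otimes\tr)\delta_j\Upsilon_{j,y}$ is a sum of products of two normalized traces, containing at most three resolvents in all. A trace with one resolvent is at most $\mathcal R\sqrt{N\im S}$, and a trace with two is at most $\mathcal RN\im S$. When there are three resolvents, one of the factors is some $g_{a_{jk}b_{jl}}$. Therefore
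\begin{equation}\label{Gg}
N^{-1}|\mathcal Gg_y|\le\mathcal R\,(1+\im S)\big(1+\max_{j,k,l}|g_{a_{jk}b_{jl}}|\big).
\end{equation}
The same estimates hold for the conjugates $\overline{g_y(w)}=g_{y^*}(\bar w)$.

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion and the positivity of $A$ are in Proposition \ref{masa}. We verify the hypotheses of Proposition \ref{crit}. Fix $\theta\in C_c^\infty(\C)$ equal to $1$ near zero. We repeatedly use the following remark. If a quantity is $o(1)$ and is bounded by $\mathcal R$, then its $L^1(\PP)$ norm tends to zero in measure as a function of $E$.

\emph{Condition (C1).} Let $\Phi$ be as in \eqref{Phi}. Apply \eqref{IBP} to $\Theta_j$ and
\[
\tilde F=\Phi(S(w))\prod_y\theta(\epsilon_y(w)),
\]
where $y$ runs over the polynomials indexing the $g_y$ in $\mathcal Q-g_c$. Summing over $j$ gives
\[
\EE\Big[\tilde F\,(\mathcal Q-g_c)+N^{-2}\sum_j\nabla_{j,\Theta_j}\tilde F\Big]=0 .
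\]
On the support of the cutoffs, $|g_y|\le C(E)(1+|S|)$. By \eqref{HS}, $N^{-2}|\nabla_{j,\Theta_j}g_y|\le\mathcal R\im S$. The decay of $\Phi$ then shows that the integrand is bounded by $\mathcal R$.

By \eqref{qe2}, the cutoffs are locally equal to $1$ outside a set of vanishing measure. Moreover $N^{-2}\sum_j\nabla_{j,\Theta_j}S(w')=-\Gamma_1(w',w)$. By Lemma \ref{coef}, the integrand is thus
\[
-A\Big[(S-m)(S-\bar m)\Phi+\sum_\alpha\frac1{x_\alpha-w}\Big(\frac{\partial\Phi}{(x_\alpha-w)^2}+\frac{\bar\partial\Phi}{(x_\alpha-\bar w)^2}\Big)\Big]+o(1).
\]
Since $A>0$, we obtain (C1) with an error tending to zero in measure in $E$.

\emph{Condition (C2).} In the time variable $s$ the generator is $\mathcal G/N$. From $\nabla_{j,Y}S=-\partial_z\tr(Y\Theta_j)$ we get
\[
N^{-1}\mathcal GS=-\tfrac12\mathcal Q',\qquad N^{-2}\sum_{j,p,q}\nabla_{j,e_{pq}}S(w')\,\nabla_{j,e_{qp}}S(w)=\Gamma_2(w',w).
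\]
By Lemma \ref{coef}, every test function $F$ satisfies $N^{-1}\mathcal GF=\mathcal LF+o(1)$.

Let $\tilde F$ be $F$ multiplied by all the cutoffs $\theta(\epsilon_{a_{jk}b_{jl}}(w_p))$. It is a smooth bounded function of $X^N$. On its support, the $S(w_p)$ and the $g_{a_{jk}b_{jl}}(w_p)$ are bounded by $C(E)$. So \eqref{HS} and \eqref{Gg} give $N^{-1}|\mathcal G\tilde F|\le\mathcal R$. Consequently
\[
\varepsilon_N(E,s)=\EE|\tilde F-F|+\EE|N^{-1}\mathcal G\tilde F-\mathcal LF|
\]
tends to zero in measure in $E$ for each $s$, and is at most $C(E)$ for $s$ in a compact set. As $\tilde F-\int N^{-1}\mathcal G\tilde F\,ds$ is a martingale, the $L^1$ norm in (C2) is at most
\[
\varepsilon_N(E,r)+\varepsilon_N(E,s)+\int_r^s\varepsilon_N(E,s')\,ds' .
\]

\emph{Conclusion.} It suffices to check (C2) for countably many test functions, since the pairs $(F,\mathcal LF)$ can be approximated uniformly. So every subsequence has a further subsequence with the following property. For almost every $E\in\Sigma$, conditions (C1) and (C2) hold on a set $\mathcal T$ of full measure which contains $s_1,\dots,s_k$.

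Fix such an $E$, and apply Proposition \ref{crit} with $\mathscr F^N_s=\mathscr F_{t+s/N}$. Here $\kappa=\pi\rho(E)$. By \eqref{scale} and Theorem \ref{liouville}, the law of $(\Xi^{N,E}_{s_i})_{i\le k}$ converges to that of $(\mathcal S_{\gamma(E)s_i})_{i\le k}$. This holds conditionally on any events $B_N\in\mathscr F_{t-T_N/N}$ whose probabilities are bounded below.

We may assume that the function $F$ in the theorem is real. Take for $B_N$ the event on which the conditional expectation in the theorem exceeds its claimed limit by $\varepsilon$, or falls short of it by $\varepsilon$. We see that $\PP(B_N)\to0$. Hence the integrand in the theorem tends to zero at $E$. Dominated convergence completes the proof, since the original subsequence was arbitrary.
\end{proof}

\section{Special cases}\label{special}

\subsection{Two projections}
Let $X_1=P$ and $X_2$ be projections with traces in $(0,1)$. In case (b), formula \eqref{AV} reads
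\[
A(E)=2\big(\phi_E(X_1^2)\,\phi_E(X_1X_2^2X_1)-E^2\big).
\]
For projections this is $2E(1-E)$. By \cite[Theorem 1.1]{Ham}, $\rho(E)=\kappa_t(2\arccos\sqrt E)/(2\pi\sqrt{E(1-E)})$. Here $\kappa_t$ is the density, for normalized arc length, of the non-atomic part of the law of $(2X_1-1)(2X_2-1)$. The local clock of the Jacobi process is therefore
\[
\gamma(E)=\frac{\kappa_t(2\arccos\sqrt E)^2}{2\pi^2}.
\]

\subsection{Sums}
In case (a),
\[
A(E)=2\big(\phi_E(X_2^2)-\phi_E(X_2)^2\big),
\]
which is twice the conditional variance of one summand given the sum. The initial matrices may commute. For example, take independent diagonal matrices with bounded, non-constant i.i.d.\ entries, and condition on them. Then $\mu$ is the $t$-free convolution of Benaych-Georges and L\'evy \cite{BGL}, which interpolates between the classical and the free convolution. The eigenvalues are independent at time zero, and they follow Dyson's dynamics at every positive time.

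\subsection{Free initial operators}
Conjugate the initial matrices by independent Haar unitaries and condition on these. The hypotheses hold almost surely, with free limits, and the liberation process is now stationary. Theorem \ref{main} then describes the equilibrium dynamics of sums, products and polynomials of randomly rotated matrices, with $\mu$ given by free independence.

\subsection{Composite polynomials}
If $h=f(g)$ with $f$ real and $g$ self-adjoint, the eigenvalues of $H^N$ are the images under $f$ of those of $g(X^N)$. Eigenvalues coming from different preimages of $E$ cross without repulsion. This already happens for the square of a Hermitian Brownian motion, so an assumption excluding composite polynomials is needed in cases (c) and (d).

\end{document}
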